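\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\upshape{(\roman*)}}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}

\begin{document}
\title[Kahn's conjecture and the Upper Matching Conjecture]{A proof of Kahn's conjecture, and of the Upper Matching Conjecture for large degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kahn's conjecture on independent sets of a given size: whenever $2d$ divides $n$, a disjoint union of copies of $K_{d,d}$ has the most independent sets of each size among $d$-regular graphs on $n$ vertices. It even maximizes the ratio of consecutive counts, as conjectured by Davies, Jenssen, Perkins and Roberts. We also prove the Upper Matching Conjecture of Friedland, Krop and Markstr\"om for every $n$ once $d$ exceeds an absolute constant. Together with a theorem of Davies, Jenssen and Perkins, this leaves at most finitely many graphs for which that conjecture could fail.
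\end{abstract}

\maketitle

\section{Introduction}

For a finite simple graph $G$, write $i_k(G)$ for the number of independent sets with $k$ vertices and $m_k(G)$ for the number of matchings with $k$ edges. The generating functions
\[
Z_G(x)=\sum_k i_k(G)x^k\qquad\text{and}\qquad Z^m_G(x)=\sum_k m_k(G)x^k
\]
are the partition functions of the hard-core and monomer-dimer models. When $2d$ divides $n$, let $H_{d,n}$ be the $n$-vertex graph whose components are all copies of $K_{d,d}$.

Among $d$-regular graphs on $n$ vertices, $H_{d,n}$ maximizes both polynomials at every $x>0$. For independent sets this is due to Kahn~\cite{Kahn}, Galvin and Tetali~\cite{GT}, and Zhao~\cite{Zhao}. For matchings it is due to Davies, Jenssen, Perkins and Roberts~\cite{DJPR1}. Two conjectures assert that the same is true one coefficient at a time.

\begin{conj}[Kahn~\cite{Kahn}]\label{conjK}
If $G$ is $d$-regular on $n$ vertices and $2d\mid n$, then $i_k(G)\le i_k(H_{d,n})$ for every $k$.
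\end{conj}

\begin{conj}[Upper Matching Conjecture; Friedland, Krop, Markstr\"om~\cite{FKM}]\label{conjM}
If $G$ is $d$-regular on $n$ vertices and $2d\mid n$, then $m_k(G)\le m_k(H_{d,n})$ for every $k$.
\end{conj}

Approximate forms of these conjectures were proved in~\cite{CGT,IK,Perkins,DJPR1}. Davies, Jenssen, Perkins and Roberts~\cite{DJPR2} obtained the exact inequalities for $k>\eps n$ and $n$ large in terms of $d$ and $\eps$. The strongest previous result is that of Davies, Jenssen and Perkins~\cite{DJP}: both conjectures hold for all $k$ provided that $n\ge n_0(d)$. We remove this hypothesis entirely for independent sets.

\begin{theorem}\label{thmInd}
Let $d\ge2$, let $2d\mid n$, and let $G$ be $d$-regular on $n$ vertices. Then $i_k(G)/i_k(H_{d,n})$ is nonincreasing in $k$ for $0\le k\le n/2$. In particular,
\[
i_k(G)\le i_k(H_{d,n})\qquad\text{for all }k.
\]
If $G\not\cong H_{d,n}$, this inequality is strict for $4\le k\le n/2$.
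\end{theorem}

The case $d=1$ is trivial, so this proves Conjecture~\ref{conjK}. The monotonicity says that $H_{d,n}$ maximizes $i_{k+1}/i_k$, a stronger statement conjectured in~\cite{DJPR1}. For matchings we remove the hypothesis on $n$ for all but finitely many degrees.

\begin{theorem}\label{thmMatch}
There is an absolute constant $d_0$ with the following property. If $d\ge d_0$, $2d\mid n$, and $G$ is $d$-regular on $n$ vertices, then
\[
m_k(G)\le m_k(H_{d,n})\qquad\text{for all }k.
\]
If $G\not\cong H_{d,n}$, this inequality is strict for $4\le k\le n/2$.
\end{theorem}

Applying~\cite{DJP} to each $d<d_0$, we find that Conjecture~\ref{conjM} holds for every $d$ as soon as $n$ exceeds an absolute constant. We do not settle the finitely many remaining cases.

\subsection{New techniques}

The quantity $(k+1)i_{k+1}(G)/i_k(G)$ is the expected \emph{free volume}: the mean number of vertices that can be added to a uniformly random independent $k$-set. We bound it by induction on $n/(2d)$, conditioning on the part of the independent set that lies in one neighborhood. The conditioning destroys regularity. We therefore prove a statement about all induced subgraphs of $G$, with an error term that counts boundary vertices adjacent to the random set. The inductive step reproduces this error term with no loss.

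For matchings we study $\Delta=\log(Z^m_{H_{d,n}}/Z^m_G)$. This function is increasing on the positive axis and analytic near it. A harmonic measure estimate then shows that it varies too slowly to reverse the comparison of the $k$th coefficients, unless $k$ is close to $0$ or $n/2$. For $k$ close to $n/2$ we prove a stability estimate that gains a factor $\log d$. It reduces the problem to graphs that are close to $H_{d,n}$, which we treat by switchings.

\subsection{Related work}

Zhao's survey~\cite{ZhaoSurvey} describes the area. Extensions of the bound on the total number of independent sets include~\cite{SSSZ} for irregular graphs and~\cite{CFGY} for regular hypergraphs. Free volume was used to bound $i_k$ and $m_k$ by Perkins~\cite{Perkins}.

Several of our ingredients have earlier sources. Conditioning on a neighborhood and double counting is the basis of the occupancy method~\cite{DJPR1}, and identity~\eqref{eqDual} below is a vertex-centered form of the linear programming duality used there. The plan of passing from stability of a partition function to its coefficients comes from~\cite{DJPR2}. The dominance of triangles and $4$-cycles for small $k$ is the main idea of~\cite{DJP}. We also use Godsil's path tree recursion~\cite{Godsil}, and Lemma~\ref{lemHoles} is an easy relative of an estimate of Kahn and Kim~\cite{KK}.

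\subsection{Organization}

Section~\ref{secOutline} derives the two theorems from one proposition and four lemmas. The proposition, which gives Theorem~\ref{thmInd}, is proved in Section~\ref{secInd}. The lemmas on matchings are proved in Sections~\ref{secStab}--\ref{secNear}. Section~\ref{secExt} contains further consequences and open questions.

\section{Proof outline for Theorems~\ref{thmInd} and~\ref{thmMatch}}\label{secOutline}

Throughout, $G=(V,E)$ is $d$-regular with $d\ge2$. We write $N(S)$ for the set of vertices with a neighbor in $S$, and $a_+=\max(a,0)$.

\subsection{Independent sets}

For $q\ge1$ put
\[
\phi_q(k)=\frac{(k+1)\,i_{k+1}(H_{d,2qd})}{i_k(H_{d,2qd})}\quad(0\le k<qd),\qquad \phi_q(k)=0\quad(k\ge qd).
\]
Let $\cI_k(W)$ be the family of independent $k$-subsets of $W\subseteq V$.

\begin{prop}\label{propFree}
Let $q\ge1$ and $k\ge0$. Suppose that $W\subseteq Y\subseteq V$ and $|Y|\ge 2qd$, and put $\eps(I)=|Y\cup N(I)|-2qd$. Then
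\[
(k+1)\,|\cI_{k+1}(W)|\le\sum_{I\in\cI_k(W)}\bigl(\phi_q(k)+\eps(I)\bigr).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thmInd}]
Take $W=Y=V$ and $q=n/(2d)$. Then $\eps=0$, and the proposition is the asserted monotonicity.

Suppose that $G\not\cong H_{d,n}$. By monotonicity it suffices to find a strict inequality at $k=3$ or $k=4$. By inclusion-exclusion, $i_3(H_{d,n})-i_3(G)$ is the number of triangles of $G$. If there are none, then $i_4(H_{d,n})-i_4(G)$ is the number of $4$-cycles of $H_{d,n}$ minus that of $G$. This is positive, because $H_{d,n}$ is the only triangle-free $d$-regular graph on $n$ vertices in which every three-edge path closes to a $4$-cycle.
\end{proof}

\subsection{Matchings}\label{secSetup}

In all our statements about matchings, $d$ is sufficiently large, $n=2qd$, and \emph{no component of $G$ is $K_{d,d}$}. The positive constants $c,C$ and all implied constants are absolute, and $o(\cdot)$ refers to $d\to\infty$, uniformly in $G$. Set
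\[
H=H_{d,n},\qquad \nu=n/2,\qquad \rho_k=\frac{m_k(G)}{m_k(H)},\qquad \Delta(x)=\log\frac{Z^m_H(x)}{Z^m_G(x)}.
\]
In the monomer-dimer model at fugacity $x$, a matching $M$ has probability proportional to $x^{|M|}$. Its uncovered vertices are called \emph{holes}. We use three known results.
\begin{itemize}
\item For every graph $F$, all zeros of $Z^m_F$ are real and negative (Heilmann and Lieb~\cite{HL}). Thus $|M|$ is distributed as a sum of independent Bernoulli variables.
\item For $x>0$ we have $x\Delta'(x)=\E_H|M|-\E_G|M|\ge0$ \cite[Theorem~3]{DJPR1}. Thus $\Delta$ is nonnegative and nondecreasing on $[0,\infty)$.
\item A graph with $2\ell$ vertices and maximum degree at most $d$ has at most $(d!)^{\ell/d}$ perfect matchings (Bregman, Kahn--Lov\'asz; see~\cite{AF}).
\end{itemize}

Let $T$ be the number of triangles of $G$, and let $\Theta$ be the number of walks $v_0v_1v_2v_3$ with $v_0v_3\notin E$. We measure the distance of $G$ from $H$ by
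\[
\mu=(\Theta+dT)/d^4.
\]
A vertex that starts no such walk lies in a $K_{d,d}$ component. Hence $\Theta\ge n$ and $\mu\ge n/d^4$.

\begin{lemma}\label{lemSmall}
We have $\rho_k\le1$ for $k\le3$ and $\rho_k<1$ for $4\le k\le\nu^{1/3}$. Moreover $\Delta(n^{-2})\ge n^{-8}$.
\end{lemma}

\begin{lemma}\label{lemGap}
We have $\Delta(1)\ge c\mu\log d$.
\end{lemma}

\begin{lemma}\label{lemTransfer}
There is an absolute constant $\sigma_0$ such that the following holds. For $0<k<\nu$, let $\lambda$ be the fugacity at which $\E_H|M|=k$, let $\sigma^2$ be the variance of $|M|$ in $H$ at this fugacity, and let $\delta=\Delta(\lambda)$.
\begin{enumerate}
\item We have $\sigma^2\ge\frac14\min(k,\nu-k)$ and $\lambda\ge n^{-2}$. If $\nu-k\le\nu^{1/3}$ then $\lambda\ge1$.
\item We have $\rho_k\le C(1+\sigma)e^{-\delta}$.
\item If $\sigma\ge\sigma_0$ and $\delta\ge\exp(-\sigma^{1/5})$, then $\rho_k\le e^{-\delta/2}$.
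\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemNear}
There is an absolute constant $\mu_0>0$ such that, if $\mu\le\mu_0$ and $K=\lceil4\log^{10}(1/\mu)\rceil$, then
\[
\rho_{\nu-j}\le\rho_{\nu-K}+e^{-\sqrt d/2}\qquad\text{for }1\le j<K.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thmMatch}]
Adding a $K_{d,d}$ component to both $G$ and $H$ preserves the conclusion, including strictness. So we may assume that $G$ is nonempty and has no such component.

Lemma~\ref{lemSmall} covers $k\le\nu^{1/3}$. It also covers $k=\nu$, since $\rho_\nu=\lim_{x\to\infty}e^{-\Delta(x)}$. If $\nu^{1/3}\le k\le\nu-\nu^{1/3}$, then $\sigma^2\ge\nu^{1/3}/4$ and $\delta\ge n^{-8}$, so Lemma~\ref{lemTransfer}(iii) gives $\rho_k<1$.

Now let $k=\nu-j$ with $1\le j\le\nu^{1/3}$. By Lemmas~\ref{lemGap} and~\ref{lemTransfer}(i), $\delta\ge c\mu\log d\ge\mu$. Decrease $\mu_0$ if necessary so that $\log^5(1/\mu_0)\ge\sigma_0$. If $\mu>\mu_0$, then $\delta$ is larger than any given constant. We get $\rho_k<1$ from Lemma~\ref{lemTransfer}(ii) when $\sigma<\sigma_0$, and from (iii) otherwise.

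If $\mu\le\mu_0$, then $K=O(\log^{10}d)$ is less than $\nu^{1/3}$. For $j\ge K$ we have $\sigma\ge\log^5(1/\mu)$, so (iii) gives $\rho_{\nu-j}\le e^{-\mu/2}$. For $j<K$, Lemma~\ref{lemNear} and $\mu\ge d^{-4}$ then give $\rho_{\nu-j}\le e^{-\mu/2}+e^{-\sqrt d/2}<1$.
\end{proof}

\section{Proof of Proposition~\ref{propFree}}\label{secInd}

Put $X=Y\setminus W$. Given $I\in\cI_\ell(W)$, call the vertices of $W\setminus(I\cup N(I))$ \emph{free}, let $f(I)$ be their number, and let $z(I)=|N(I)\cup X|$. The set $Y\cup N(I)$ is partitioned into $I$, the free vertices, and $N(I)\cup X$. Therefore
\begin{equation}\label{eqfz}
f(I)-\eps(I)=2qd-\ell-z(I).
\end{equation}
The sum of $f$ over $\cI_k(W)$ is $(k+1)|\cI_{k+1}(W)|$. So the proposition says that the mean of $z$ over $\cI_k(W)$, if this family is nonempty, is at least $B=2qd-k-\phi_q(k)$. We use induction on $q$.

\subsection{The base cases}

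\begin{lemma}
Proposition~\ref{propFree} holds if $q=1$, if $k\le2$, if $k\ge qd$, or if $(q,k)=(2,3)$.
\end{lemma}

\begin{proof}
If $k=0$ then $B=0$. If $k\ge qd$ then $B\le k\le|N(I)|$, by regularity. If $k=1$, or if $q=1$ and $1\le k<d$, then $B=d\le|N(I)|$.

In the two remaining cases we use the following bound. For $I\in\cI_\ell(W)$ with $f=f(I)$ and $z=z(I)$, at most $d(z-\ell)$ edges join $N(I)\cup X$ to free vertices. Hence
\begin{equation}\label{eqExtend}
\sum_{u\text{ free}}z(I+u)\ge f(z+d)-d(z-\ell),\qquad\text{where }f\ge2qd-\ell-z.
\end{equation}
We count ordered independent sets, and prove the bound on the mean separately for each first vertex $u_1$. Since $B\le2d$ in both cases, we may assume that $d\le z(\{u_1\})\le2d$.

Let $k=2$ and $q\ge2$. Then $B=2d-b$ with $b=d(d-1)/(2qd-d-1)$. Writing $z=z(\{u_1\})$, we have
\[
\sum_{u_2}\bigl(z(\{u_1,u_2\})-B\bigr)\ge(2qd-1-z)(z-d+b)-d(z-1).
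\]
The right side is concave in $z$, zero at $z=d$, and nonnegative at $z=2d$. This settles the case.

Let $(q,k)=(2,3)$. Then $B=2d-dp$, where $p=(d-2)/(7d-2)$ is the proportion of independent triples of $H_{d,4d}$ that lie in one component. Put $y(I)=2d-z(I)$. If $\ell\in\{1,2\}$ and $y=y(I)\in[-d,d]$, then
\[
\sum_{u\text{ free}}y(I+u)\le(d-\ell)y.
\]
Indeed, for $y\ge0$ the sum is at most $y(y-\ell)$ by~\eqref{eqExtend}. For $y<0$ it is at most $fy$, and $f\ge d-\ell$. Write $y_\ell=y(\{u_1,\dots,u_\ell\})$, so that $0\le y_1\le d$ and $|y_2|\le d$. Using $f\ge2d-\ell+y_\ell$ twice, we obtain
\begin{align*}
\sum_{u_2,u_3}(dp-y_3)&\ge\sum_{u_2}\bigl(dp(2d-2+y_2)-(d-2)y_2\bigr)
=p\sum_{u_2}\bigl(2d(d-1)-(6d-2)y_2\bigr)\\
&\ge p(d-1)\bigl(2d(2d-1+y_1)-(6d-2)y_1\bigr)\\
&=p(d-1)(4d-2)(d-y_1)\ge0.\qedhere
\end{align*}
\end{proof}

\subsection{The weights}

Let $q\ge2$, let $P(x)=2(1+x)^d-1$ be the independence polynomial of $K_{d,d}$, and let $h_\ell=[x^\ell]P^{q-1}$. We have
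\[
(P^q)'=2qd(1+x)^{d-1}P^{q-1}\qquad\text{and}\qquad 2(1+x)(P^q)'=2qd(P^q+P^{q-1}).
\]
Comparing coefficients gives, for $0\le k<qd$,
\begin{equation}\label{eqphi}
\phi_q(k)=\frac{2qd-2k}{2-\pi_*},\qquad\text{where}\quad \pi_*=\frac{h_k}{\sum_i\binom{d-1}{i}h_{k-i}}.
\end{equation}
Here $\pi_*=0$ if $k>(q-1)d$, and otherwise
\[
\frac1{\pi_*}=\sum_{i=0}^k\binom ki\prod_{t=1}^i\frac{(d-t)_+}{\phi_{q-1}(k-t)}.
\]
Since $\phi_1$ is nonincreasing, these formulas show by induction that every $\phi_q$ is nonincreasing.

From now on fix $q\ge2$ and $3\le k<qd$ with $(q,k)\ne(2,3)$. To avoid dividing by zero, take $\eta>0$ smaller than all positive values of $\phi_{q-1}$. For $1\le t\le k$ and $0\le i\le k$ define
\[
a_t=\max(\phi_{q-1}(k-t),\eta),\qquad r_t=\frac{(d-t)_+}{a_t},\qquad w_i=\binom ki r_1\cdots r_i,\qquad \pi=\Bigl(\sum_{i=0}^kw_i\Bigr)^{-1}.
\]
Then $a_t$ is nondecreasing in $t$, $r_t$ is nonincreasing, and $\pi\to\pi_*$ as $\eta\to0$. Define functions of $\alpha\ge0$ by
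\[
g_k(\alpha)=\pi,\qquad g_{t-1}(\alpha)=\pi+\frac{k-t+1}{t}\cdot\frac{(d-t)_+}{a_t+\alpha}\,g_t(\alpha).
\]
Unwinding the recursion gives $g_0(0)=1$. Put
\[
\theta=g_1(0),\qquad \kappa=r_1\theta=\frac{1-\pi}{k},\qquad \Lambda=\frac\pi k\sum_{i=1}^k iw_i.
\]

\begin{lemma}\label{lemWeights}
For $1\le t\le k$ and $\alpha\ge0$:
\begin{enumerate}
\item $g_t(\alpha)\le\theta$ and $r_tg_t(\alpha)\le\kappa$;
\item $(d-1)(\theta-g_1(\alpha))\le(\Lambda-\kappa)\alpha$;
\item $\theta+\kappa+\Lambda\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $\xi_t=(k-t+1)r_t/t$ are nonincreasing, and
\[
g_t(\alpha)\le g_t(0)=\pi(1+\xi_{t+1}+\xi_{t+1}\xi_{t+2}+\dots+\xi_{t+1}\cdots\xi_k).
\]
This gives (i). For (ii), note that
\[
g_1(\alpha)=\frac{\pi}{w_1}\sum_{i=1}^kw_i\prod_{t=2}^i\frac{a_t}{a_t+\alpha}\ge\theta-\frac{\pi\alpha}{w_1a_1}\sum_{i=1}^k(i-1)w_i,
\]
and that $w_1a_1=k(d-1)$.

We have $\frac{w_{i+1}}{w_1}=w_i\frac{(k-i)r_{i+1}}{k(i+1)r_1}$. So, with $r_{k+1}=0$, statement (iii) is equivalent to
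\[
\sum_{i=1}^kw_i\Bigl(k-1-i-\frac{k-i}{i+1}\cdot\frac{r_{i+1}}{r_1}\Bigr)\ge0.
\]
The terms with $i\le k-3$ are nonnegative. Since $a_k=2(q-1)d$ and $a_{k-1}=a_k-d-1$, we have $r_k\le1/2$ and $r_{k-1}\le\min(1,r_1)$. The last three terms therefore sum to
\[
w_{k-2}\Bigl(1-\frac2{k-1}\Bigl(\frac{r_{k-1}}{r_1}\Bigl(1+\frac{r_k}k\Bigr)+\frac{r_{k-1}r_k}k\Bigr)\Bigr)
\ge w_{k-2}\Bigl(1-\frac2{k-1}\Bigl(\frac{r_{k-1}}{r_1}+\frac{2r_k}k\Bigr)\Bigr).
\]
This is nonnegative if $k\ge4$. If $k=3$ then $q\ge3$, so $a_2\ge3d-1$ and $a_2-a_1=d+1-d(d-1)/a_2\ge2d/3$. Thus $r_2/r_1\le a_1/a_2\le1-2r_3/3$, and the expression is again nonnegative.
\end{proof}

\subsection{The inductive step}

For independent $I\subseteq W$ and $v\in V$, let $t_v=|I\cap N(v)|$, let $f_v$ be the number of free neighbors of $v$, and let $s_v=d-t_v-f_v$. Thus $s_v$ counts the neighbors of $v$ that lie in $N(I)$ or outside $W$.

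Fix an ordered pair $(u,v)$ of adjacent vertices with $u\in W$. For $I\ni u$ put
\[
\alpha=\alpha(I)=|N(u)\cap N(I\setminus N(v))|.
\]
For a function $F$ of $I$, define
\[
C_t[F]=\sum_{\substack{I\in\cI_{k+1}(W)\\ u\in I,\ t_v=t+1}}F(I)\quad(0\le t\le k),\qquad
D_t[F]=\sum_{\substack{I\in\cI_{k}(W)\\ u\in I,\ t_v=t}}F(I)\quad(1\le t\le k).
\]
Adding a free neighbor of $v$ to $I$ does not change $\alpha$. Hence for every function $\omega=\omega(\alpha)$ and $1\le t\le k$,
\begin{equation}\label{eqUp}
t\,C_t[\omega]=D_t[(d-t-s_v)\omega].
\end{equation}

Call $\omega$ \emph{admissible} if it is a nonnegative mixture of the functions $\alpha\mapsto\beta^\alpha$ with $0<\beta\le1$. Sums and products of admissible functions are admissible, and so is $1/(a+\alpha)=\int_0^1\beta^{a+\alpha-1}\,d\beta$ for $a>0$. In particular each $g_t$ is admissible. The induction hypothesis is used only in the next lemma.

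\begin{lemma}\label{lemDown}
Suppose that Proposition~\ref{propFree} holds for $q-1$. If $\omega$ is admissible and $1\le t\le k$, then
\[
(k-t+1)\,C_{t-1}[\omega]\le D_t[(a_t+\alpha+s_v+\eps)\omega].
\]
\end{lemma}

\begin{proof}
We may assume that $\omega=\beta^\alpha$. We also fix $S=I\cap N(v)$ on both sides; this is an independent $t$-set containing $u$. Form a random set $R\subseteq N(u)$ by including each vertex independently with probability $1-\beta$. Apply the proposition, with parameters $q-1$ and $k-t$, to
\[
W'=W\setminus\bigl(N(v)\cup N(S)\cup N(R)\bigr),\qquad Y'=Y\setminus\bigl(N(v)\cup N(u)\bigr),
\]
and average over $R$. The set $J=I\setminus S$ lies in $W'$ with probability $\beta^{\alpha(I)}$. So it remains to show that
\[
|Y'\cup N(J)|-2(q-1)d\le\eps(I)+\alpha+s_v.
\]
The set $Y\cup N(I)$ contains $Y'\cup N(J)$. It also contains the $d-\alpha$ vertices of $N(u)\setminus N(J)$ and the $d-s_v$ vertices of $(N(v)\cap W)\setminus N(I)$. These three sets are disjoint, which proves the inequality.
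\end{proof}

We apply Lemma~\ref{lemDown} in two ways. First take the constant $\omega=r_tg_t(0)/t$, and then take $\omega=(d-t)_+g_t(\alpha)/(t(a_t+\alpha))$. The sums $D_t$ are empty for $t>d$, so \eqref{eqUp} and Lemma~\ref{lemWeights}(i) give, respectively,
\begin{align}
C_{t-1}[g_{t-1}(0)-\pi]&\le C_t[g_t(0)]+\tfrac1tD_t[(\theta+\kappa)s_v+\kappa\eps+\kappa\alpha],\label{eqStep1}\\
C_{t-1}[g_{t-1}(\alpha)-\pi]&\le C_t[g_t(\alpha)]+\tfrac1tD_t[(\theta+\kappa)s_v+\kappa\eps].\label{eqStep2}
\end{align}
By \eqref{eqUp} and Lemma~\ref{lemWeights}(ii) we also have $C_1[g_1(0)]\le C_1[g_1(\alpha)]+(\Lambda-\kappa)D_1[\alpha]$. We can either sum \eqref{eqStep1} over all $t$, or use \eqref{eqStep1} for $t=1$ and \eqref{eqStep2} for $t\ge2$. Both sums telescope, and we obtain
\begin{equation}\label{eqChain}
C_0[1]-\pi\sum_{t=0}^kC_t[1]\le\sum_{t=1}^k\tfrac1tD_t[(\theta+\kappa)s_v+\kappa\eps]
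+\min\Bigl\{\kappa\sum_{t=1}^k\tfrac1tD_t[\alpha],\ \Lambda D_1[\alpha]\Bigr\}.
\end{equation}

We sum \eqref{eqChain} over all adjacent pairs $(u,v)$ with $u\in W$ and $v\notin X$. Below, $I$ ranges over $\cI_k(W)$. For fixed $v$, the left sides add up to $\sum_I(\one_{t_v=0}-\pi)f_v$. The first terms on the right add up to $\sum_{I:\,t_v\ge1}((\theta+\kappa)s_v+\kappa\eps)$.

If $v\in W$, we use the second entry of the minimum. For $I$ counted by $D_1$, the set $I'=I-u+v$ belongs to $\cI_k(W)$ and meets $N(u)$ only in $v$. Moreover $\alpha(I)\le s_u(I')$, and $(I',u)$ determines $(I,u,v)$. So these pairs contribute at most $\Lambda\sum_I\sum_{u\in N(I)}s_u$.

If $v\notin Y$, we use the first entry. Let $m(I)$ be the number of vertices with at least two neighbors in $I$. Then $\alpha(I)\le m(I)$ and $|N(I)\setminus Y|\le\eps(I)$. So these pairs contribute at most $\kappa\sum_I\eps(I)m(I)$.

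For the omitted vertices $v\in X$ we use the trivial bound $(\one_{t_v=0}-\pi)f_v\le d\,\one_{t_v=0}$. Since $|N(I)|+m(I)\le dk$ and $\kappa k=1-\pi$, Lemma~\ref{lemWeights}(iii) now yields
\[
\sum_I\sum_{v\in V}(\one_{t_v=0}-\pi)f_v\le\sum_I\Bigl(\sum_{v\in N(I)}s_v+d|X\setminus N(I)|+(1-\pi)d\,\eps(I)\Bigr).
\]
We have $\sum_vf_v=df(I)$ and $\sum_{v\in N(I)}(f_v+s_v)=d|N(I)|-dk$, so this simplifies to
\[
(1-\pi)\sum_I\bigl(f(I)-\eps(I)\bigr)\le\sum_I\bigl(z(I)-k\bigr).
\]
By \eqref{eqfz}, it follows that $(2-\pi)\sum_I(f(I)-\eps(I))\le(2qd-2k)|\cI_k(W)|$. Letting $\eta\to0$ and using \eqref{eqphi} completes the proof of Proposition~\ref{propFree}.\qed

\section{Stability in the monomer-dimer model}\label{secStab}

We return to the setting of Section~\ref{secSetup}. For $v\notin S\subseteq V$ let $p(S,v)=Z^m_{G-S-v}(x)/Z^m_{G-S}(x)$. For $x>0$ this is the probability that $v$ is a hole, given that all vertices of $S$ are holes. It satisfies
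\begin{equation}\label{eqRec}
\frac1{p(S,v)}=1+x\sum_{u\in N(v)\setminus S}p(S+v,u).
\end{equation}

\subsection{Small fugacity}

\begin{proof}[Proof of Lemma~\ref{lemSmall}]
For a directed path $P=v_0\dots v_i$, let $y_P=p(\{v_0,\dots,v_{i-1}\},v_i)$, and let $b_P$ be the number of paths $P'$ that extend $P$ by one vertex at its end. Then $1/y_P=1+x\sum_{P'}y_{P'}$. The corresponding quantities for $H$ are $b_i=(d-\lceil i/2\rceil)_+$ and the functions $y_i$ defined by $1/y_i=1+xb_iy_{i+1}$. By backward induction, all these functions are analytic and bounded by $2$ for complex $|x|\le1/(8d)$. We have
\[
y_P-y_i=-xy_Py_i\Bigl((b_P-b_i)y_{i+1}+\sum_{P'}(y_{P'}-y_{i+1})\Bigr).
\]
The sum of $y_P-y_0$ over one-vertex paths is $2x\Delta'(x)$. Iterating gives
\begin{equation}\label{eqPaths}
2x\Delta'(x)=\sum_{i\ge0}(-x)^{i+1}\sum_{P\text{ of length }i}(b_P-b_i)w_P(x),
\end{equation}
where $w_P(0)=1$ and $|w_P|\le2^{2i+3}$ on this disc.

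Let $W_\ell$ count the walks of length $\ell$ whose ends are adjacent, if $\ell$ is even, or nonadjacent, if $\ell$ is odd. Then $W_1=0$ and $W_2=6T$. For $\ell\ge3$, shortcutting the first three steps when possible gives $W_\ell\le\Theta d^{\ell-3}+d^2W_{\ell-2}$. Hence $W_\ell\le3\ell\mu d^{\ell+1}$. Since $d-b_P$ is the number of neighbors of $v_i$ on $P$,
\[
\sum_{P\text{ of length }i}|b_P-b_i|\le\sum_{\ell=1}^iW_\ell d^{i-\ell}\le3i^2\mu d^{i+1}.
\]
So \eqref{eqPaths} is $O(\mu)$ on the disc. The difference $b_P-b_i$ is $0$ for $i\le1$, is $-\one_{v_0v_2\in E}$ for $i=2$, and is $\one_{v_0v_3\notin E}-\one_{v_1v_3\in E}$ for $i=3$. By Cauchy's estimates, $\Delta(x)=\sum_{\ell\ge3}c_\ell x^\ell$ with
\[
c_3=T,\qquad c_4=\Theta/8+O(dT),\qquad |c_\ell|\le C\mu(8d)^\ell.
\]
This proves the claim for $k\le3$. It also gives $\Delta(n^{-2})\ge\Theta n^{-8}/9\ge n^{-8}$.

Let $4\le k\le\nu^{1/3}$, and put $\xi=k/(\nu d)$ and $A=T\xi^3+\Theta\xi^4$. Then $d\xi=o(1)$ and $\mu(d\xi)^4\le A=O(n(d\xi)^3)=o(1)$. Consequently
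\[
1-e^{-\Delta(x)}=Tx^3+\frac\Theta8x^4+\sum_\ell e_\ell x^\ell\qquad\text{with}\quad\sum_\ell|e_\ell|\xi^\ell=o(A).
\]
A matching with fewer than $k$ edges has between $\nu d-2kd$ and $\nu d$ extensions by one edge. So for $\ell\le k$,
\[
\frac{k(k-1)\cdots(k-\ell+1)}{(\nu d)^\ell}\le\frac{m_{k-\ell}(H)}{m_k(H)}\le2\xi^\ell.
\]
Taking the coefficient of $x^k$ in $Z^m_H-Z^m_G=Z^m_H(1-e^{-\Delta})$ gives $1-\rho_k\ge cA-o(A)>0$.
\end{proof}

\subsection{Intermediate fugacity}

Fix $x\in[d^{-1/2},d^{-1/3}]$ and put $\tau=\sqrt{d/x}$. Then $\tau\ge d^{2/3}$ and $1\le x\tau=d/\tau=\sqrt{xd}\le d^{1/3}$. Let $U$ be the set of holes of the random matching $M$, let $t_v=|N(v)\cap U|$, and let $s=\lfloor\sqrt d/2\rfloor$.

\begin{lemma}\label{lemHoles}
In every $d$-regular graph, $\tau/(3d)\le p(S,v)\le2\tau/d$ whenever $|S|\le s$. Moreover $\Pr(t_v>5\tau)\le2^{-s}$.
\end{lemma}

\begin{proof}
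Let $z_i\ge1$ be the minimum of $1/p(S,v)$ over $|S|\le i$ and $v\notin S$. For $i\le\sqrt d$, two applications of \eqref{eqRec} give
\[
z_i\ge1+\frac{x(d-\sqrt d)}{1+xd/z_{i+2}}.
\]
The right side is increasing in $z=z_{i+2}$. For $z\le\frac12\sqrt{xd}$ it is at least $1+z(1-d^{-1/2})(1-z/(xd))\ge z+\frac12$. Thus $z_i\ge\min(z_{i+2}+\frac12,\frac12\sqrt{xd})$. Iterating $\lceil d^{1/3}\rceil$ times gives $z_{s+1}\ge\frac12\sqrt{xd}$. This is the upper bound, and the lower bound follows from it by \eqref{eqRec}. Finally $\E\binom{t_v}s\le(2\tau)^s/s!$, and Markov's inequality gives the tail bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemGap}]
Since $\Delta$ is nondecreasing, it suffices to prove that $x\Delta'(x)\ge c\mu$ for every $x$ in the range above.

\emph{Step 1: an identity for $\Delta'$.} Let $\psi_0,\dots,\psi_{d-1}$ be real numbers and let $\gamma_t=\psi_{t-1}-\psi_t$. In what follows, terms with a zero coefficient are omitted. Given a hole $v$ and a covered neighbor $u$, delete the edge $uw\in M$. This bijection shows that
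\[
\E\sum_{v\in U}(d-t_v)\psi_{t_v}=x\,\E\sum_{(v,u,w)}\psi_{t_v-1-\one_{vw\in E}},
\]
where the last sum is over directed paths $vuw$ in $G[U]$. Therefore
\begin{multline}\label{eqDual}
\E\sum_{v\in U}\bigl((d-t_v)\psi_{t_v}-xt_v(t_v-1)\psi_{t_v-1}\bigr)\\
=x\,\E\Bigl[\sum_{uv\in E(G[U])}(t_u-t_v)(\psi_{t_v-1}-\psi_{t_u-1})+\sum_{(v,u,w)}\gamma_{t_v-1}\Bigr],
\end{multline}
where now $(v,u,w)$ ranges over ordered triangles of $G[U]$.

Let $\bar t=\E_H[t_v\mid v\in U]$, which is at most $2\tau$ by Lemma~\ref{lemHoles}. Choose $\psi$ so that
\begin{equation}\label{eqpsi}
(d-t)\psi_t-xt(t-1)\psi_{t-1}=\bar t-t
\end{equation}
for $0\le t\le d-1$. In $H$ the right side of \eqref{eqDual} vanishes, and so does $\E_H\sum_{v\in U}(\bar t-t_v)$. Hence \eqref{eqpsi} also holds for $t=d$. As $\E\sum_{v\in U}t_v=2\E|M|/x$, the left side of \eqref{eqDual} is $\bar tn-2(\bar t+1/x)\E|M|$. This is zero for $H$, so for $G$ it equals
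\begin{equation}\label{eqLHS}
2(\bar t+1/x)\,x\Delta'(x)\le6\tau\,x\Delta'(x).
\end{equation}

\emph{Step 2: a lower bound on $\gamma$.} Taking differences in \eqref{eqpsi} once and then twice gives
\begin{align*}
(2xt+1)\psi_t+xt(t-1)(\psi_t-\psi_{t-1})+(d-t-1)(\psi_t-\psi_{t+1})&=1,\\
(4x(t-1)+2)\gamma_t+x(t-1)(t-2)(\gamma_t-\gamma_{t-1})+(d-t-1)(\gamma_t-\gamma_{t+1})&=2x\psi_t,
\end{align*}
for $0\le t\le d-1$ and $1\le t\le d-1$ respectively. Each operator on the left obeys a minimum principle: a sequence with nonnegative image is nonnegative, as one sees by looking at its least entry. Let $f_t=1/(t+\tau)$. The first operator sends $f$ to at most $(2xt+1+x\tau)f_t\le2x$, so $2x\psi_t\ge f_t$. The second sends $f^2$ to at most $(4xt+2+2x\tau)f_t^2\le4xf_t$, so $4x\gamma_t\ge f_t^2$.

In particular every term on the right of \eqref{eqDual} is nonnegative. Let $U'=\{v\in U:t_v\le5\tau\}$, let $Q=\sum_{uv\in E(G[U'])}(t_u-t_v)^2$, and let $T'$ count the triangles of $G[U']$. Then \eqref{eqDual} and \eqref{eqLHS} give
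\begin{equation}\label{eqDirichlet}
x\Delta'(x)\ge c\tau^{-3}\,\E[Q+T'].
\end{equation}
By Lemma~\ref{lemHoles}, $\E T'\ge c(\tau/d)^3T$.

\emph{Step 3: a lower bound on $\E Q$.} Fix an edge $uv$. For an edge $e$ disjoint from it put $\xi_{uv}(e)=|e\cap N(v)|-|e\cap N(u)|$. If $u,v\in U$ then $t_u-t_v=\sum_{e\in M}\xi_{uv}(e)$. Deleting $e$ from $M$ therefore gives
\[
\E\bigl[\one_{u,v\in U}(t_u-t_v)^2\bigr]=x\sum_e\E\bigl[\one_{\{u,v\}\cup e\subseteq U}\,\xi_{uv}(e)\bigl(\xi_{uv}(e)+t_u-t_v\bigr)\bigr].
\]
If $u,v\in U$, we also have
\[
\sum_{e\subseteq U\setminus\{u,v\}}\xi_{uv}(e)=\sum_{w\in N(v)\cap U}(t_w-t_u)-\sum_{w\in N(u)\cap U}(t_w-t_v).
\]
Multiply this by $t_u-t_v$ and sum over the edges of $G[U]$. The result is
\[
\sum_{v\in U}\ \sum_{u,w\in N(v)\cap U}(t_u-t_v)(t_w-t_u)\ge-\sum_{v\in U}t_v\sum_{u\in N(v)\cap U}(t_u-t_v)^2,
\]
where we discarded the squares $(\sum_u(t_u-t_v))^2$. Let $\Xi=\sum_{uv}\sum_e\xi_{uv}(e)^2$. With Lemma~\ref{lemHoles}, we conclude that
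\[
x\Bigl(\frac\tau{3d}\Bigr)^4\Xi\le\E\sum_{uv\in E(G[U])}\bigl(1+x(t_u+t_v)\bigr)(t_u-t_v)^2\le11x\tau\,\E Q+O(nd^42^{-s}).
\]
All but at most $12dT$ of the walks counted by $\Theta$ are induced paths. Each of these contributes $1$ to $\Xi$, through its first and last edges. So $\Xi\ge\Theta-12dT$, and \eqref{eqDirichlet} gives
\[
x\Delta'(x)\ge c(\Xi+dT)/d^4-O(nd^42^{-s})\ge c'\mu.
\]
The last step uses $\mu\ge n/d^4$.
\end{proof}

\section{From partition functions to coefficients}\label{secTransfer}

\begin{proof}[Proof of Lemma~\ref{lemTransfer}]
(i) Let $t$ be the number of holes on one side of $K_{d,d}$ at fugacity $\lambda$. Put $a=\E t=(\nu-k)/q$ and $b=d-a=k/q$. We have $\lambda(i+1)^2\Pr(t=i+1)=(d-i)\Pr(t=i)$. So $S=\lambda t^2-(d-t)$ satisfies
\[
\E[Sf(t)]=\E\bigl[(d-t)(f(t+1)-f(t))\bigr]
\]
for every function $f$. Taking $f=1$ gives $\lambda=b/\E t^2$. Hence $\lambda\ge1/(qd^2)\ge n^{-2}$. If $\nu-k\le\nu^{1/3}$, then $a\le d^{1/3}$, and $\E t^2\le a^2+a$ gives $\lambda\ge1$.

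Taking $f=t$ gives $\operatorname{Cov}(S,t)=b$. Taking $f=S$, and using $\E t^2\ge\max(a,a^2)$, gives
\[
\E S^2\le b\bigl(1+\lambda(2a+1)\bigr)\le b(1+3b/a).
\]
By Cauchy--Schwarz, $\sigma^2/q=\operatorname{Var}t\ge ab/(a+3b)\ge\frac14\min(a,b)$.

(ii) At fugacity $\lambda$,
\begin{equation}\label{eqRho}
\rho_k=e^{-\delta}\,\frac{\Pr_G(|M|=k)}{\Pr_H(|M|=k)}.
\end{equation}
If the mean of a sum of independent Bernoulli variables is an integer, then it is a mode~\cite{Darroch}. Chebyshev's inequality thus gives $\Pr_H(|M|=k)\ge c/(1+\sigma)$, which proves (ii).

(iii) By (ii) we may assume that $\delta\le4\log\sigma$. Let $D(s)=\Delta(\lambda e^s)$. This function is analytic for $|\operatorname{Im}s|<\pi$, and $0\le D\le\delta$ on $[-1,0]$. By the mean value theorem, each of $D'$ and $D''$ is $O(\delta)$ at some point of $[-1,0]$.

For $0<p<1$, the second derivative of $\log(1-p+pe^s)$ is $p(1-p)e^s/(1-p+pe^s)^2$. It is positive for real $s$, and its modulus is within constant factors of $p(1-p)$ for complex $|s|\le1$. Let $\sigma_G^2$ be the variance of $|M|$ in $G$. Summing over the Bernoulli variables, at a real point where $D''=O(\delta)$, shows that $\sigma_G^2=O(\sigma^2)$. Hence $D''=O(\sigma^2)$ on the whole unit disc. Integrating twice, we find that on this disc
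\[
|D(s)|\le C\sigma^2\le\delta\exp(2\sigma^{1/5}).
\]

We apply the two-constants theorem~\cite[Section~4.3]{Ransford} in the unit disc slit along $[-1,0]$. It says that an analytic function bounded by $\delta e^L$ in the domain and by $\delta$ on the slit is bounded by $\delta e^{L\omega(s)}$ at $s$, where $\omega(s)$ is the harmonic measure of the circle. The map $s\mapsto\sqrt s$ onto a half-disc shows that $\omega(s)=O(\sqrt{|s|})$. Thus $|D(s)|\le2\delta$ for $|s|\le c\sigma^{-2/5}$. By the Schwarz lemma,
\[
|D(i\theta)-\delta|\le C\sigma^{2/5}\delta|\theta|\le1\qquad\text{for real }|\theta|\le\sigma^{-1/2}.
\]

Let $\varphi_G$ and $\varphi_H$ be the characteristic functions of $|M|$, so that $\varphi_G(\theta)=\varphi_H(\theta)e^{\delta-D(i\theta)}$. A Bernoulli variable contributes a factor of squared modulus $1-2p(1-p)(1-\cos\theta)$. So $|\varphi_G|$ and $|\varphi_H|$ decrease on $[0,\pi]$, and $|\varphi_H(\theta)|\le e^{-c\sigma^2\theta^2}$ there. Both are therefore $O(e^{-c\sigma})$ at $\theta=\sigma^{-1/2}$, and hence for $\sigma^{-1/2}\le|\theta|\le\pi$. Fourier inversion gives
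\[
\bigl|{\Pr}_G(|M|=k)-{\Pr}_H(|M|=k)\bigr|\le C\sigma^{2/5}\delta\int_{\mathbb R}|\theta|e^{-c\sigma^2\theta^2}\,d\theta+Ce^{-c\sigma}=O(\delta\sigma^{-8/5}).
\]
By \eqref{eqRho}, $\rho_k\le e^{-\delta}(1+O(\delta\sigma^{-3/5}))\le e^{-\delta/2}$ when $\sigma_0$ is large.
\end{proof}

\section{Nearly perfect matchings}\label{secNear}

In this section $\mu\le\mu_0$, where $\mu_0$ is a sufficiently small absolute constant. In particular $n\le d^4$. We first show that $G$ has the same coarse structure as $H$.

\begin{lemma}\label{lemBlocks}
There is a partition of $V$ into \emph{sides} $V_1,\dots,V_{2q}$, grouped into $q$ \emph{opposite} pairs, with the following properties. Call an edge a \emph{cross edge} if it does not join opposite sides, and let $m$ be the number of cross edges.
\begin{enumerate}
\item We have $m=O(\mu d^2)$ and $\sum_i(d-|V_i|)_+\le4m/d$.
\item No vertex has more than $0.6d$ neighbors in a side that is not opposite to its own.
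\end{enumerate}
\end{lemma}

\begin{proof}
Let $a(v,w)=|N(v)\cap N(w)|$ and $b(v,w)=d-a(v,w)$. Then $b$ is a pseudometric, $\sum_wa(v,w)=d^2$, and $\sum_{v,w}a(v,w)b(v,w)=\Theta$. Call $v$ \emph{good} if $\sum_wa(v,w)b(v,w)\le d^3/1000$. All but $O(\mu d)$ vertices are good.

If $v$ is good, the vertices $w$ with $b(v,w)>d/100$ contribute at most $d^2/10$ to $\sum_wa(v,w)$. So at least $0.9d$ vertices lie within distance $d/100$ of $v$. It follows that two good vertices $v,v'$ cannot have $0.1d\le b(v,v')\le0.9d$, since the vertices near $v'$ would then prevent $v$ from being good. Hence $b<0.1d$ is an equivalence relation on good vertices, and each class has at least $0.8d$ elements.

The sum of $b$ over pairs in a common class is $O(\Theta/d)=O(\mu d^3)$. The sum of $a$ over all other pairs of vertices is also $O(\mu d^3)$. For $v$ in a class $A$,
\[
d(|A|-d)=\sum_{w\in A}b(v,w)-\sum_{w\notin A}a(v,w).
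\]
Summing absolute values over good $v$ gives $\sum_A\bigl||A|-d\bigr|=O(\mu d)$. Since $n=2qd$, there are exactly $2q$ classes.

For each $u\in V$, let $A(u)$ be a class containing the most neighbors of $u$. At least $d\,|N(u)\setminus A(u)|$ ordered pairs from $N(u)$ do not lie in a common class. Therefore
\begin{equation}\label{eqStray}
\sum_u|N(u)\setminus A(u)|=O(\mu d^2).
\end{equation}
Call $u$ \emph{typical} if it is good and has at least $0.9d$ neighbors in $A(u)$. All but $O(\mu d)$ vertices are typical. Any two typical vertices of a class $A$ share more than $0.9d$ neighbors, so they have the same value of $A(u)$, which we denote by $\bar A$. By double counting, some typical vertex of $\bar A$ has more than $0.1d$ neighbors in $A$. So $A\mapsto\bar A$ is an involution. It has no fixed point, since $\bar A=A$ would give at least $cd^3$ triangles, whereas $T\le\mu d^3$.

Define the sides by $V_A=\{u:A(u)=\bar A\}$, with $V_A$ opposite to $V_{\bar A}$. The sets $V_A$ and $A$ contain the same typical vertices. Since $u$ has at most $d/2$ neighbors in any class other than $A(u)$, this proves (ii). Together with \eqref{eqStray} it gives $m=O(\mu d^2)$. Finally, each of the at least $d/2$ vertices of $V_{\bar A}$ lies on at least $d-|V_A|$ cross edges. This completes the proof of (i).
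\end{proof}

A \emph{block} is the bipartite graph between two opposite sides. A matching $M$ has \emph{level} $j$ if it has $2j$ holes. Let $M^+$ be its set of cross edges. Call $M$ \emph{balanced} if any two opposite sides contain equally many holes; this depends only on $M^+$.

Take $K$ as in Lemma~\ref{lemNear}, and let $r=\lceil e^3m/d+\sqrt d\,\rceil$. Then $K=O(\log^{10}d)$, and
\begin{equation}\label{eqParam}
K^6r/d=O\bigl(\mu\log^{60}(1/\mu)+d^{-1/2}\log^{60}d\bigr)
\end{equation}
is as small as we wish. Let $\cB_j$ be the set of balanced matchings of level $j$ with $|M^+|<r$. Let $\cU_j$ be the set of unbalanced matchings of level $j$ with $|M^+|\le r$.

Write $h_j=m_{\nu-j}(H)$. Then
\[
\sum_jh_jz^j=d!^q\,Q_d(z)^q,\qquad\text{where}\quad Q_L(z)=\sum_s\binom Ls\frac{z^s}{s!}.
\]
Double counting gives $h_{j+1}\le(\nu-j)h_j\le(j+1)^2h_{j+1}$. In particular $h_j\le h_{j+1}\le\nu h_j$ for $j<K$.

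The next lemma compares growth rates with those in $H$. Balanced matchings may fall slightly behind, while unbalanced matchings gain a definite factor.

\begin{lemma}\label{lemRatio}
For $0\le j<K$,
\[
\frac{|\cB_j|}{h_j}\le\frac{|\cB_K|}{h_K}+\frac{K}{\nu h_j}\sum_{M\in\cB_j}\Bigl(\frac{4m}d+2|M^+|\Bigr)
\qquad\text{and}\qquad
\frac{|\cU_{j+1}|}{h_{j+1}}\ge\Bigl(1+\frac1{3K^3}\Bigr)\frac{|\cU_j|}{h_j}.
\]
\end{lemma}

\begin{proof}
We use a truncated likelihood ratio order (see~\cite{Karlin}). For power series with nonnegative coefficients, write $f\succeq g$ if $f_tg_s\ge f_sg_t$ whenever $0\le s<t\le K$. This relation is transitive on series that have a nonzero coefficient of degree at most $K$. By the Cauchy--Binet formula, it is preserved when both sides are multiplied by a series whose coefficients are log-concave without internal zeros. All multipliers below are products of such series.

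Fix a matching $F$ of at most $r$ cross edges, and let $Z_F(z)$ count the matchings with $M^+=F$ by level. It suffices to prove the inequalities for each $F$ separately. We may assume that $Z_F$ has a nonzero coefficient of degree at most $K$, and then so does every product compared with it below.

After deleting the vertices of $F$, let the $i$th block have sides of sizes $L_i$ and $L_i+\alpha_i$, where $\alpha_i\ge0$. The sum of the $\alpha_i$ is even, and
\[
\ell:=\sum_i(d-L_i)_+\le4m/d+2|F|\le3r.
\]
Let $f_{i,s}$ count the matchings of size $L_i-s$ in this bipartite graph. Then $f_i=\sum_sf_{i,s}z^s$ has only real zeros, and $Z_F=\prod_iz^{\alpha_i/2}f_i$. Counting deletions of one edge gives
\begin{equation}\label{eqDelete}
(s+1)(s+1+\alpha_i)f_{i,s+1}\ge(L_i-s)f_{i,s}.
\end{equation}

Suppose first that every $\alpha_i$ is zero. Then \eqref{eqDelete} gives $Z_F\succeq\prod_iQ_{\min(L_i,d)}$. Mark $(d-L_i)_+$ vertices on one side of the $i$th component of $H$. The ratio of the $j$th coefficients of $\prod_iQ_{\min(L_i,d)}$ and $Q_d^q$ is the probability that a uniform matching of level $j$ in $H$ covers all marked vertices. This lies in $[1-j\ell/\nu,1]$. Hence $[z^K]Z_F/h_K\ge(1-K\ell/\nu)[z^j]Z_F/h_j$, which proves the first inequality.

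Suppose now that some $\alpha_i$ is positive. Then $Z_F(0)=0$, so we may take $j\ge1$. Put
\[
B_\alpha(z)=\sum_{s\ge0}\frac{z^{s+\alpha/2}}{s!\,(s+\alpha)!}.
\]
By \eqref{eqDelete}, $Z_F\succeq\prod_iB_{\alpha_i}((d-4r)z)$. For $\alpha\ge2$ we have $B_\alpha\succeq B_{\alpha-2}$, after dividing both by $z^{1/2}$ if $\alpha$ is odd. It follows that $\prod_iB_{\alpha_i}\succeq\Phi B_0^{q-a}$, where $(\Phi,a)$ is either $(B_2,1)$ or $(B_1^2,2)$. In both cases
\[
[z^t]\Phi=\frac t{t+1}\,[z^t]B_0^a,
\]
using Vandermonde's identity in the second.

Let $R_j=[z^j]\Phi B_0^{q-a}/[z^j]B_0^q$. If the factor $t/(t+1)$ were replaced by $t$, this ratio would be exactly $aj/q$. Thus $0<R_j\le aj/q$. The function $t/(t+1)-t/(2K^2)$ is nonnegative and nondecreasing on $\{0,\dots,K\}$. By the multiplication rule, $R_j-aj/(2K^2q)$ is therefore nondecreasing in $j\le K$. It follows that $R_{j+1}\ge(1+\frac1{2K^3})R_j$. Since $B_0(dz)^q\succeq Q_d^q$, we obtain
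\[
\frac{[z^{j+1}]Z_F}{h_{j+1}}\ge\Bigl(1+\frac1{2K^3}\Bigr)\Bigl(1-\frac{4r}d\Bigr)\frac{[z^j]Z_F}{h_j}.
\]
The second inequality now follows from \eqref{eqParam}.
\end{proof}

Two switchings show that there are enough unbalanced matchings for the gain to exceed the loss.

\begin{lemma}\label{lemSwitch}
For $1\le j<K$,
\[
\sum_{M\in\cB_j}\Bigl(\frac md+|M^+|\Bigr)\le\frac{CK^2r}d\bigl(|\cU_{j-1}|+|\cU_j|+|\cU_{j+1}|\bigr).
\]
\end{lemma}

\begin{proof}
Let $M\in\cB_j$ and $ab\in M^+$. At least $0.36d^2$ pairs $(a_1,b_1)\in N(a)\times N(b)$ do not lie in opposite sides. This is clear if $N(a)$ or $N(b)$ has at most $0.6d$ vertices in every side. Otherwise it follows from Lemma~\ref{lemBlocks}(ii), because $ab$ is a cross edge. For all but $O(rd)$ of these pairs, $a_1$ and $b_1$ lie on distinct edges $a_1a_2$ and $b_1b_2$ of $M\setminus M^+$.

Replace $ab,a_1a_2,b_1b_2$ by $aa_1,bb_1$. The new holes $a_2,b_2$ are not in opposite sides, so the result lies in $\cU_{j+1}$. The operation can be undone once we know $ab$ and the two new holes. Therefore
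\[
\sum_{M\in\cB_j}|M^+|\le\frac{CK^2m}{d^2}|\cU_{j+1}|\le\frac{CK^2r}d|\cU_{j+1}|.
\]

Next, at least $m-2d|M^+|$ cross edges meet no edge of $M^+$. Add one of them to $M$, and delete the at most two edges of $M$ that meet it. The result lies in $\cU_{j-1}\cup\cU_j\cup\cU_{j+1}$. To undo this operation, we specify the new cross edge and the former partners, if any, of its ends. These partners are now holes. Hence
\[
\sum_{M\in\cB_j}\bigl(m-2d|M^+|\bigr)\le r(2K+1)^2\bigl(|\cU_{j-1}|+|\cU_j|+|\cU_{j+1}|\bigr).
\]
The two bounds together prove the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemNear}]
Let $u=|\cU_K|/h_K$. By Lemma~\ref{lemRatio}, $|\cU_i|\le uh_i\le u\nu h_j$ for $i\in\{j-1,j,j+1\}$. Lemmas~\ref{lemRatio} and~\ref{lemSwitch} and estimate \eqref{eqParam} now give
\[
\frac{|\cB_j|+|\cU_j|}{h_j}\le\frac{|\cB_K|}{h_K}+\frac{CK^3r}{d}\,u+\Bigl(1-\frac1{4K^3}\Bigr)u\le\frac{|\cB_K|+|\cU_K|}{h_K}\le\rho_{\nu-K}.
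\]
Every other matching of level $j$ has at least $r$ cross edges. To count these, choose $r$ cross edges and the holes, and apply the Kahn--Lov\'asz bound to what remains. Since $(d!)^{1/d}\ge d/e$ and $h_j\ge h_0=d!^q$, their number is at most
\[
\binom mr n^{2K}(d!)^{(\nu-r)/d}\le\Bigl(\frac{e^2m}{rd}\Bigr)^rn^{2K}h_j\le e^{-r}d^{8K}h_j\le e^{-\sqrt d/2}h_j.\qedhere
\]
\end{proof}

\section{Extensions}\label{secExt}

Proposition~\ref{propFree} contains more than Theorem~\ref{thmInd}. Taking $Y=V$ and $W$ arbitrary shows that $i_k(F)/i_k(H_{d,n})$ is nonincreasing for every induced subgraph $F$ of a $d$-regular graph on $n$ vertices with $2d\mid n$. The proposition also needs no divisibility assumption. If $G$ is $d$-regular on $n\ge2d$ vertices and $q=\lfloor n/(2d)\rfloor$, it gives
\[
i_k(G)\le\frac1{k!}\prod_{\ell=0}^{k-1}\bigl(\phi_q(\ell)+n-2qd\bigr).
\]

Two questions about matchings remain open. The first is Conjecture~\ref{conjM} for the finitely many graphs with $d<d_0$ and $n<n_0(d)$. We have not computed $d_0$. Since the proof needs $\mu_0\log d$ to be large, the value it gives is far beyond the reach of an exhaustive search. The second is whether $m_k(G)/m_k(H_{d,n})$ is nonincreasing in $k$, as also conjectured in~\cite{DJPR1}. A positive answer would settle the first question as well.

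\end{document}
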